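# On the Ramanujan conjecture for cohomological automorphic representations of large weight over CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a CM field. We prove bounds towards the Ramanujan conjecture for cohomological cuspidal automorphic representations of $\mathrm{GL}_n(\mathbb A_F)$ which tend to zero as the weight grows, with no self-duality assumption. If $F$ is imaginary, $n\ge3$ and $0<\delta<1/(2n-3)$, then for almost all weights of size $T$ the exponent is less than $T^{-\delta}$, at every finite place and in every level. This requires no hypothesis on the attached Galois representations.

## 1 Introduction

Let $F$ be a CM field, possibly totally real, and let $\pi$ be a cohomological cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_F)$. For a finite place $v$, a number $\theta(\pi_v)\in[0,\frac12)$ measures the failure of temperedness (see §2). If $\pi_v$ is unramified, then $q_v^{\theta(\pi_v)}$ is the largest absolute value of its unitarily normalized Satake parameters. The Ramanujan conjecture predicts $\theta(\pi_v)=0$.

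The conjecture is known for polarizable $\pi$ (see [Car]). Matsumoto [Mat, Theorem 1.5] proved it for $n=2$ in every weight, after the cases of weight zero [ACC+] and of parallel weight [BCGNT].

For the remaining $\pi$, the bounds known to us are those valid for all cuspidal representations, and they do not improve with the weight. The classical ones are $\frac12-\frac1{n^2+1}$ [LRS], and $\frac5{14}$ and $\frac9{22}$ for $n=3$ and $4$ [BB]. See also the recent preprint [IB], which we do not use.

We extend Matsumoto's theorem to higher dimensions in an asymptotic form.

### 1.1 Main theorems

If $\pi$ has weight $\lambda$, we put $H_\tau:=(\lambda_{\tau,i}+n-i)_{1\le i\le n}$ for $\tau:F\hookrightarrow\mathbb C$. The *gaps* of $\pi$ are the positive integers $\lambda_{\tau,i}-\lambda_{\tau,i+1}+1$.

For a family of integers $H=(h_i)$, let $S^kH$ be the family of sums $\sum a_ih_i$, indexed by the $a_i\in\mathbb Z_{\ge0}$ with $\sum a_i=k$. Let $H+H'$ be the family of all sums $h_i+h'_j$.

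**Definition 1.1.** A family of $N$ integers is *well spaced* if any two members with different indices differ by at least $N$. The weight $\lambda$ is *$k$-generic* if $S^kH_\tau$ is well spaced for every $\tau$.

**Theorem 1.2** (Theorem 5.1). *Let $n\ge2$ and $k\ge\lfloor n/2\rfloor$. Let $\pi$ be a cohomological cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_F)$ of $k$-generic weight. Then for every finite place $v$ of $F$,*
$$\theta(\pi_v)<\frac1{2k}.$$

For example, let $n=3$, and suppose that the two gaps $a,b$ at each $\tau$ satisfy $\min(a,b,|a-b|)\ge6$. Then $\theta(\pi_v)<\frac14$ for all $v$.

If $F$ is imaginary, all the gaps are determined by those at the embeddings in a fixed CM type. These form a vector of $(n-1)[F^+:\mathbb Q]$ positive integers.

**Corollary 1.3** (Corollary 5.2). *Let $F$ be imaginary, $n\ge3$ and $0<\delta<1/(2n-3)$. Among the gap vectors with entries at most $T$, all but a proportion $O(T^{(2n-3)\delta-1})$ have the following property: every cohomological cuspidal $\pi$ with these gaps satisfies $\theta(\pi_v)<T^{-\delta}$ at every finite place $v$.*

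The next theorem allows arbitrary additive relations in the weight. We say that $\pi$ satisfies **condition $(*)$** if at least one of the following holds.

(a) For some $\tau$, any two disjoint subsets of $H_\tau$ with the same number $d\ge1$ of elements have sums differing by at least $d$.

(b) For some finite place $u$, the representation $\pi_u$ is unramified and tempered, and no quotient $\alpha_i/\alpha_j$ $(i\ne j)$ of its Satake parameters is a root of unity.

(c) For every finite extension $E/F$, the Galois representations $r_\iota(\pi)|_{G_E}$ are irreducible for all $l$ in a set of Dirichlet density one and all $\iota:\overline{\mathbb Q}_l\cong\mathbb C$.

Condition (a) is automatic for $n\le3$.

**Theorem 1.4** (Theorem 5.4). *Let $n\ge2$, let $p$ be a prime and let $\eta>0$. There is a constant $C=C(n,p,\eta)$ with the following property. Let $F$ be any CM field, and let $\pi$ be a cohomological cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_F)$ satisfying $(*)$, with all gaps at least $C$. Then $\theta(\pi_v)<\eta$ for every $v\mid p$.*

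Both theorems come from one inequality.

**Theorem 1.5** (Theorem 4.3). *Let $v$ be a finite place of $F$. For $1\le j\le m$, let $F_j$ be a subfield of $F$, let $v_j$ be its place below $v$, and let $k_j\ge1$. Let $\pi_j$ be a cohomological cuspidal automorphic representation of $\mathrm{GL}_{n_j}(\mathbb A_{F_j})$ satisfying $(*)$, and let $H_{j,\tau}$ be the family attached to $\pi_j$ and $\tau|_{F_j}$. Suppose that*
$$S^{k_1}H_{1,\tau}+\dots+S^{k_m}H_{m,\tau}$$
*is well spaced for every $\tau:F\hookrightarrow\mathbb C$. Then*
$$\sum_{j=1}^m k_j\,\theta(\pi_{j,v_j})<\frac12 .$$

**Remark 1.6.** These results fall short of the Ramanujan conjecture for $n\ge3$.

1. They give nothing for small weights such as $\lambda=0$. They also make no assertion about the existence of non-polarizable $\pi$ in a given weight.
2. The constant in Theorem 1.4 is ineffective.
3. If $F$ is totally real and $n\ge3$, the weight of a cuspidal $\pi$ is never $2$-generic. Theorem 1.4 and Corollary 5.3 do apply to such fields.

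### 1.2 New ideas in this paper

Amplification by symmetric powers goes back to Langlands [Lan]. As in [ACC+], [BCGNT] and [Mat], potential automorphy suffices for it. We use Matsumoto's potential automorphy theorem for sufficiently regular weights, together with the compatibility at $l=p$ of A'Campo, Hevesi, Thorne and Whitmore [AHTW]. In higher dimensions there are three further difficulties.

First, $r_\iota(\pi)$ is not known to be irreducible. We need an irreducible constituent of $\mathrm{Sym}^kr_\iota(\pi)$ which retains the largest exponent and satisfies the local duality required in [Mat]. We use a Cartan product. The duality comes from primes $l$ whose Frobenius is complex conjugation, as in [PT] and [Mat]. In [PT] the individual constituents are controlled by purity, which is unavailable here. Condition $(*)$ replaces it (Lemma 3.3).

Second, [Mat] obtains the decomposed genericity of symmetric powers from the weak Ramanujan property of $\mathrm{GL}_2$. We deduce it from the Hodge–Tate weights (Lemma 3.6).

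Third, we do not assume that the monodromy operator of $r_\iota(\pi)$ at $v$ is the expected one. Lemma 2.3 shows that a degeneration of this operator cannot lower the largest exponent.

For Theorem 1.4 we multiply together hypothetical counterexamples of very different weights, in the spirit of the arguments of Landau and Siegel on exceptional zeros.

### 1.3 Organization of this paper

Section 2 treats exponents of Weil–Deligne representations. Section 3 constructs the constituent described above. Section 4 proves Theorem 1.5, and Section 5 deduces the other results.

### 1.4 Notation

Our conventions are those of [Mat, §1.4]. Frobenius elements are geometric, and the cyclotomic character $\varepsilon$ has Hodge–Tate weight $-1$. The complex conjugation of a CM field is $c$. The relation $\sim$ and potential diagonalizability are as in [BLGGT, §1.4].

For $\sigma\in G_{\mathbb Q_l}$ and an $l$-adic representation $X$, we write ${}^\sigma X$ for the result of applying $\sigma$ to the coefficients. Thus $\mathrm{HT}_{\sigma\tau}({}^\sigma X)=\mathrm{HT}_\tau(X)$.

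Let $E$ be a number field. A de Rham character $\chi$ of $G_E$ comes from an algebraic Hecke character, so it has a weight $\mathrm{wt}(\chi)\in\mathbb Z$. For $u\nmid l$, and for embeddings with $\iota\tau'=\overline{\iota\tau}$, we have
$$|\iota\chi(\mathrm{Frob}_u)|^2=q_u^{\mathrm{wt}(\chi)},\qquad \mathrm{HT}_\tau(\chi)+\mathrm{HT}_{\tau'}(\chi)=\mathrm{wt}(\chi).\tag{1.1}$$
See [BLGGT, §A.2].

## 2 Some observations on exponents

Let $K/\mathbb Q_p$ be finite, with residue field of order $q$.

**Definition 2.1.** Let $D$ be a Weil–Deligne representation of $W_K$ over $\mathbb C$. Let $\mathcal N$ be its monodromy operator and $\Phi$ the semisimple part of a Frobenius lift. The pair $(\Phi,\mathcal N)$ is a direct sum of *strings*. On a string of length $d$, the operator $\mathcal N$ is regular nilpotent and $\Phi$ has eigenvalues
$$\alpha q^{(d-1)/2},\ \alpha q^{(d-3)/2},\ \dots,\ \alpha q^{(1-d)/2}.$$
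Such a string contributes the *exponent* $\log_q|\alpha|$, with multiplicity $d$. We write $e(D)$ for the largest exponent.

If $D^{F\text{-}ss}=\bigoplus\mathrm{Sp}_{d_i}(s_i)$, the exponents are given by the absolute values of the Frobenius eigenvalues of the $s_i$. So they are independent of all choices. They have the following properties.

1. They do not change on restriction to a finite extension of $K$.
2. Their mean is $(\dim D)^{-1}\log_q|\det\Phi|$.
3. The exponents of $D\otimes D'$ are the pairwise sums, by the Clebsch–Gordan formula.

For $\pi$ as in §1, we put $D(\pi_v):=\mathrm{rec}_{F_v}(\pi_v|\det|_v^{(1-n)/2})$.

**Proposition 2.2.** *There is an integer $w=w(\pi)$ such that $H_{\tau c}=w-H_\tau$ as sets, for all $\tau$. For every finite $v$, the exponents of $D(\pi_v)$ are symmetric about $w/2$ and lie at distance less than $\frac12$ from it. If $\pi_v$ is unramified, the Frobenius eigenvalues of $D(\pi_v)$ are permuted by $\alpha\mapsto q_v^w/\overline\alpha$.*

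*Proof.* The first assertion is [Clo, Lemme 4.9]. The others hold because the unitary twist of $\pi_v$ is generic. See [HT, Lemma I.3.8] and [Mat, §2]. ∎

We define $\theta(\pi_v):=e(D(\pi_v))-w/2$. It vanishes exactly when $\pi_v$ is tempered.

**Lemma 2.3.** *If $D^{ss}\cong D(\pi_v)^{ss}$, then $e(D)\ge w/2+\theta(\pi_v)$.*

*Proof.* Twisting both representations, we may measure exponents from $w/2$. Put $a=\theta(\pi_v)$. Let $\Sigma$ be the multiset of those numbers $\log_{q_v}|\alpha|$ which lie in $a+\frac12\mathbb Z$, where $\alpha$ runs over the Frobenius eigenvalues.

For either representation, $\Sigma$ comes from a union of whole strings. Hence its mean is the mean of the exponents lying in $a+\frac12\mathbb Z$.

For $D(\pi_v)$ these exponents belong to $\{a,a-\frac12\}$, and $a$ occurs. So the mean of $\Sigma$ exceeds $a-\frac12$. Therefore $D$ has an exponent in $a+\frac12\mathbb Z$ exceeding $a-\frac12$, and this exponent is at least $a$. ∎

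**Lemma 2.4.** *Let $l\ne p$ and $\iota:\overline{\mathbb Q}_l\cong\mathbb C$. Let $G$ be a possibly disconnected reductive group over $\overline{\mathbb Q}_l$, and let $\rho:G_K\to G(\overline{\mathbb Q}_l)$ be continuous. There is a semisimple $\gamma\in G(\overline{\mathbb Q}_l)$ such that, for every algebraic representation $X$ of $G$, the exponents of $\iota\mathrm{WD}(X\circ\rho)$ are the numbers $\log_q|\iota\alpha|$, with $\alpha$ running over the eigenvalues of $X(\gamma)$.*

*Proof.* Let $\mathcal N\in\mathrm{Lie}\,G$ be the monodromy operator, and let $\Phi\in G$ be the semisimple part of $\rho(\mathrm{Frob}_K)$. Then $\mathrm{Ad}(\Phi)\mathcal N=q^{-1}\mathcal N$. If $\mathcal N=0$, take $\gamma=\Phi$.

Otherwise choose an $\mathfrak{sl}_2$-triple $(\mathcal N,h_0,\mathcal N_0')$. Let $h$ be the component of $h_0$ in the $1$-eigenspace of $\mathrm{Ad}(\Phi)$. Then $[h,\mathcal N]=2\mathcal N$ and $h\in[\mathcal N,\mathrm{Lie}\,G]$. By Morozov's lemma there is a unique triple $(\mathcal N,h,\mathcal N')$, and uniqueness gives $\mathrm{Ad}(\Phi)\mathcal N'=q\mathcal N'$.

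Let $\mu$ be the cocharacter with derivative $h$, and put $\gamma=\Phi\,\mu(\iota^{-1}\sqrt q)$. This element is semisimple and centralizes the triple. Decomposing each eigenspace of $X(\gamma)$ under the triple gives the strings of $X\circ\rho$. ∎

## 3 Constituents of compatible systems

### 3.1 Known results

**Theorem 3.1.** *Let $\pi$ be as in §1. For each $\iota:\overline{\mathbb Q}_l\cong\mathbb C$ there is a semisimple representation $r_\iota(\pi):G_F\to\mathrm{GL}_n(\overline{\mathbb Q}_l)$ with the following properties.*

1. *For $v\nmid l$ we have $\iota\mathrm{WD}(r_\iota(\pi)|_{G_{F_v}})^{ss}\cong D(\pi_v)^{ss}$, and $r_\iota(\pi)$ is unramified at $v$ if $\pi_v$ is.*
2. *For $v\mid l$, the restriction to $G_{F_v}$ is de Rham with $\mathrm{HT}_\tau=H_{\iota\tau}$. It is crystalline if $\pi_v$ is unramified.*
3. *The Frobenius polynomials of the unramified $D(\pi_v)$ have coefficients in one number field $M_\pi\subset\mathbb C$.*

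*Proof.* For the construction and 1, see [HLTT], [Sch] and [Var]. For 2, see [AHTW, Theorem 1.2.1 and Corollary 1.2.2]. For 3, see [Clo, Théorème 3.13]. ∎

Thus the $r_\iota(\pi)$ form a regular weakly compatible system in the sense of [BLGGT, §5.1].

**Proposition 3.2** ([BLGGT, Lemma 5.3.1 and Proposition 5.3.2]). *Let $\mathcal R$ be a weakly compatible system of representations of $G_F$.*

1. *There is a finite extension $E/F$ such that the image of $G_E$ has connected Zariski closure in every member of $\mathcal R$.*
2. *Suppose that $\mathcal R$ is regular. For $l$ in a set of Dirichlet density one, every irreducible subrepresentation $X$ of every $l$-adic member has $\overline X|_{G_{F(\zeta_l)}}$ absolutely irreducible.*

### 3.2 Conjugation of the coefficients

Until the end of §4 we keep the data and hypotheses of Theorem 1.5. Enlarging $F$, we assume that it is imaginary and Galois over $\mathbb Q$. We put
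$$r_j:=r_\iota(\pi_j)|_{G_F},\qquad w_j:=w(\pi_j),\qquad w:=\sum_jk_jw_j,$$
$$V:=\bigotimes_j\mathrm{Sym}^{k_j}r_j,\qquad N:=\dim V .$$
At each embedding, any two Hodge–Tate weights of $V$ differ by at least $N$. We make three choices, all independent of $l$ and $\iota$.

* Let $\psi$ be an algebraic Hecke character of $F$ of weight $0$ whose Hodge–Tate weights are all $\pm A$. We take $A$ so large that $2A-1$ exceeds the difference of any two Hodge–Tate weights of $V$, at any two embeddings. We write $\psi$ also for its $l$-adic realizations.
* Let $E\supset F$ be a number field as in Proposition 3.2(1) for $\bigoplus r_j$.
* Let $L\subset\mathbb C$ be a finite Galois extension of $\mathbb Q$ containing all embeddings of $E$, the fields $M_{\pi_j}$ and the values of $\psi$ on ideals. If $\pi_j$ satisfies (b) at $u$, we also require $L$ to contain the Frobenius eigenvalues of $D(\pi_{j,u})$.

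We call $(l,\iota)$ *adapted* if $l$ is unramified in $L$ and complex conjugation is the Frobenius element of the place of $L$ induced by $\iota^{-1}$. By Chebotarev's theorem, the primes admitting an adapted $\iota$ have positive density.

For an adapted pair, choose $\tilde c\in G_{\mathbb Q_l}$ such that $\iota\tilde c\iota^{-1}$ is complex conjugation on $L$. By Proposition 2.2 and Chebotarev's theorem,
$${}^{\tilde c}r_j\cong r_j^\vee\varepsilon^{-w_j},\qquad {}^{\tilde c}\psi\cong\psi^{-1}.\tag{3.1}$$

By a *block* of $r_j$ we mean an irreducible constituent of $r_j|_{G_E}$. Distinct blocks have disjoint Hodge–Tate weights at each embedding, since $r_j$ is regular.

**Lemma 3.3.** *For every adapted $(l,\iota)$, with $l$ outside a fixed set of density zero, each block $b$ of $r_j$ satisfies ${}^{\tilde c}b\cong b^\vee\varepsilon^{-w_j}$.*

*Proof.* By (3.1), $b':=({}^{\tilde c}b)^\vee\varepsilon^{-w_j}$ is also a block of $r_j$. We must show that $b'=b$. This is immediate in case (c) of $(*)$.

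In case (b), we may assume $u\nmid l$. Let $\tilde u$ be a place of $E$ above $u$. The eigenvalues of $r_j(\mathrm{Frob}_{\tilde u})$ are distinct and lie in $\iota^{-1}L$. By temperedness, each satisfies $\alpha\,\tilde c(\alpha)=q_{\tilde u}^{w_j}$. So $\mathrm{Frob}_{\tilde u}$ has the same eigenvalues on $b$ and $b'$, and therefore $b'=b$.

In case (a), put $d=\dim b$. Proposition 2.2, applied at an unramified place, gives
$$|\mathrm{wt}(\det b)-dw_j|<d .$$
For $\tau:E\hookrightarrow\overline{\mathbb Q}_l$ we have $\iota\tilde c\tau=\overline{\iota\tau}$. By (1.1) and the definition of $b'$,
$$\mathrm{HT}_{\tilde c\tau}(\det b)=\mathrm{wt}(\det b)-\mathrm{HT}_\tau(\det b),$$
$$\mathrm{HT}_{\tilde c\tau}(\det b')=dw_j-\mathrm{HT}_\tau(\det b).$$
Thus, at every embedding, the sums of the Hodge–Tate weights of $b$ and of $b'$ differ by less than $d$. If $b'\ne b$, these weights form disjoint $d$-element subsets, which contradicts (a). ∎

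### 3.3 Cartan products

Let $b_j$ be a block of $r_j$ for each $j$. Let $\mathfrak h$ be the derived Lie algebra of the Zariski closure of the image of $G_E$ in $\prod\mathrm{GL}(b_j)$. Each $b_j$ is irreducible under $\mathfrak h$.

Their *Cartan product* $C(b_1,\dots,b_m)\subset\bigotimes\mathrm{Sym}^{k_j}b_j$ is the span of the tensors $\bigotimes y_j^{k_j}$, where the lines spanned by the $y_j\in b_j$ are stable under a common Borel subalgebra of $\mathfrak h$. It is stable under $G_E$. If $b_j$ has highest weight $x_j$, it is the unique irreducible $\mathfrak h$-submodule of highest weight $\sum k_jx_j$.

The first description shows that this construction commutes with conjugation of the coefficients and with character twists. The second shows that it commutes with duality, since dualizing acts additively on highest weights.

**Proposition 3.4.** *Let $(l,\iota)$ be as in Lemma 3.3, and suppose $v\nmid l$. Then $V\otimes\psi$ has an irreducible subrepresentation $X$ such that*

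1. ${}^{\tilde c}X\cong X^\vee\varepsilon^{-w}$;
2. $e(\iota\mathrm{WD}(X|_{G_{F_v}}))\ge w/2+\sum_jk_j\theta(\pi_{j,v_j})$.

*Proof.* Let $G$ be the Zariski closure of the image of $G_F$ in $\prod\mathrm{GL}(r_j)$. It is reductive, and the image of $G_E$ is dense in $G^0$.

Take $\gamma\in G$ as in Lemma 2.4 for the place $v$. Choose $f\ge1$ and a maximal torus $T\subset G^0$ containing $\gamma^f$. Define a linear form on $X^*(T)$ by
$$\nu(x):=f^{-1}\log_{q_v}|\iota x(\gamma^f)| .$$
The exponents at $v$ of a representation of $G$ are the values of $\nu$ on its weights.

Choose a Borel subgroup containing $T$ such that $\nu\ge0$ on the positive roots. The maximum of $\nu$ on the weights of $r_j$ is then attained at the highest weight $x_j$ of some block $b_j$. By Theorem 3.1(1) and Lemma 2.3,
$$\nu(x_j)\ge w_j/2+\theta(\pi_{j,v_j}).$$

Put $C=C(b_1,\dots,b_m)\subset V$, and let $W$ be the sum of its $G$-translates. Since $V$ is Hodge–Tate regular, $V|_{G_E}$ is multiplicity free. Hence every nonzero subrepresentation of $W$ contains a translate of $C$, and $W$ is irreducible. It has the weight $\sum k_jx_j$, so it satisfies 2.

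By (3.1), $W':=({}^{\tilde c}W)^\vee\varepsilon^{-w}$ is also an irreducible constituent of $V$. Lemma 3.3 and the properties of the Cartan product give $({}^{\tilde c}C)^\vee\varepsilon^{-w}\cong C$. So $C$ occurs in the restrictions to $G_E$ of both $W$ and $W'$. Multiplicity one forces $W'\cong W$.

Finally put $X=W\otimes\psi$. This twist preserves 1 by (3.1). It preserves 2 because $\psi$ has weight $0$. ∎

### 3.4 Decomposed genericity

**Definition 3.5** ([Mat, §5.2]). A representation $\overline X$ of $G_F$ over $\overline{\mathbb F}_l$ is *fully strongly decomposed generic* if there is a prime $p_0\ne l$ with the following properties.

1. The prime $p_0$ splits completely in $F$, and $\overline X$ is unramified above $p_0$.
2. For every $u\mid p_0$, the Frobenius eigenvalues satisfy $\alpha_{u,i}/\alpha_{u,j}\ne p_0$ and $\alpha_{u,i}/\alpha_{u^c,j}\ne p_0$ for all $i,j$.

**Lemma 3.6.** *For all but finitely many $l$ and every $\iota$, each subrepresentation of $V\otimes\psi$ has fully strongly decomposed generic reduction.*

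*Proof.* Put $U=V\otimes\psi$, and consider the compatible system
$$Y:=\bigoplus_{\sigma\in\mathrm{Gal}(F/\mathbb Q)}U^\sigma\otimes(U^\sigma\oplus U^{\sigma c})^\vee\otimes\varepsilon .$$
Its Hodge–Tate weights have the form $h-h'-1$, where $h\in\mathrm{HT}_\tau(U)$ and $h'$ lies in $\mathrm{HT}_\tau(U)$ or $\mathrm{HT}_{\tau c}(U)$. None of them is zero. In the first case this follows from the spacing, and in the second from the choice of $A$.

Fix one member of this system, with coefficient prime $l_0$, and regard it as a representation over $\mathbb Q_{l_0}$. Its Sen operator is invertible. By [Sen], this operator lies in the $\mathbb C_{l_0}$-span of the Lie algebra of the image. So that Lie algebra contains an invertible element.

Exponentiating a small multiple of this element, we find that $\det(1-Y(g))\ne0$ on a nonempty open subset of $G_F$. By Chebotarev's theorem, this subset contains $\mathrm{Frob}_u$ for a place $u$ of degree one, above a prime $p_0\neq l_0$ which is unramified in $F$ and at which all the data are unramified. Since $F/\mathbb Q$ is Galois, $p_0$ splits completely.

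The nonzero algebraic number $\det(1-Y(\mathrm{Frob}_u))$ is the same for all members of the system. So it is a unit at every place above $l$, for all but finitely many $l$. It is the product of the numbers $1-\alpha/(p_0\alpha')$, where $(\alpha,\alpha')$ runs over the pairs of eigenvalues of $U$ occurring in Definition 3.5. For $l\ne p_0$ these factors are $l$-integral, so each is a unit. This proves the assertion for $U$, and hence for its subrepresentations. ∎

## 4 Potential automorphy and the main inequality

We recall two results of Matsumoto.

**Proposition 4.1** ([Mat, §3.3]). *Let $K/\mathbb Q_l$ be finite and unramified. Let $\rho:G_K\to\mathrm{GL}_d(\mathcal O_{\overline{\mathbb Q}_l})$ be crystalline and Hodge–Tate regular, with weights in an interval of length at most $l-2$ at each embedding. Then $\rho$ is potentially diagonalizable. Moreover, there is a finite extension $K'/K$ such that*
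$${}^\sigma\rho|_{G_{K'}}\sim\rho^{\tau^{-1}\sigma\tau}|_{G_{K'}}$$
*for all $\sigma\in G_{\mathbb Q_l}$ and $\tau:K\hookrightarrow\overline{\mathbb Q}_l$.*

**Theorem 4.2** ([Mat, §5.4]). *Let $F$ be an imaginary CM field and let $l>8d^3$. Let $X:G_F\to\mathrm{GL}_d(\overline{\mathbb Q}_l)$ be unramified almost everywhere and de Rham above $l$. Assume the following.*

1. *$F\not\subset F^+(\zeta_l)$.*
2. *$\overline X$ is fully strongly decomposed generic.*
3. *$\overline X|_{G_{F(\zeta_l)}}$ is absolutely irreducible.*
4. *$X$ is Hodge–Tate regular and potentially diagonalizable at each place above $l$.*
5. *For some integer $w$, each $u\mid l$ admits a finite extension $K'/F_u$ with $X^c|_{G_{K'}}\sim X^\vee\varepsilon^{-w}|_{G_{K'}}$.*
6. *At each embedding, any two Hodge–Tate weights of $X$ differ by at least $d$.*

*Then for every $\iota$ there are a finite CM extension $F'/F$, a polarizable cohomological cuspidal $\pi'$ on $\mathrm{GL}_{2d}(\mathbb A_{F'})$, and a cohomological cuspidal $\Pi$ on $\mathrm{GL}_{2d^2}(\mathbb A_{F'})$ such that*
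$$r_\iota(\Pi)\cong r_\iota(\pi')\otimes X|_{G_{F'}}$$
*and $\iota\mathrm{WD}(r_\iota(\Pi)|_{G_{F'_u}})^{F\text{-}ss}\cong D(\Pi_u)$ for every $u\nmid l$.*

**Theorem 4.3.** *Under the hypotheses of Theorem 1.5, we have $\sum_jk_j\theta(\pi_{j,v_j})<\frac12$.*

*Proof.* Choose an adapted pair $(l,\iota)$ satisfying the following conditions.

* Lemmas 3.3 and 3.6 apply, and so does Proposition 3.2(2) for the regular system $V\otimes\psi$.
* We have $l>8N^3$ and $v\nmid l$, and $\psi$ and the $\pi_j$ are unramified above $l$.
* At each embedding, the Hodge–Tate weights of $V\otimes\psi$ lie in an interval of length at most $l-2$.

These conditions exclude only a set of primes of density zero, so such a pair exists. Let $X$ be given by Proposition 3.4, and put $d=\dim X\le N$. We check the assumptions of Theorem 4.2.

Assumption 1 holds because $l$ is unramified in $F$, whereas $F^+(\zeta_l)/F^+$ is totally ramified above $l$. Assumptions 2 and 3 hold by the choice of $l$. Assumption 4 follows from Theorem 3.1(2) and Proposition 4.1. Assumption 6 is the spacing hypothesis.

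For assumption 5, let $\tau:F\hookrightarrow\overline{\mathbb Q}_l$ induce the place $u\mid l$. Since $F$ is CM, we have $\tilde c\tau=\tau c$. So $c$ fixes $u$ and acts on $F_u$ as $\tau^{-1}\tilde c\tau$. By Propositions 4.1 and 3.4(1), for a finite extension $K'/F_u$,
$$X^c|_{G_{K'}}\sim{}^{\tilde c}X|_{G_{K'}}\cong X^\vee\varepsilon^{-w}|_{G_{K'}} .$$
The stable lattices are unique up to scaling here, since $\overline X$ is irreducible.

Take $F'$, $\pi'$ and $\Pi$ from Theorem 4.2, and a place $u$ of $F'$ above $v$. By Proposition 2.2, the largest exponent of $D(\Pi_u)$ exceeds the mean of its exponents by less than $\frac12$.

The Weil–Deligne representation of $r_\iota(\pi')$ at $u$ is pure, by [Car] and [BLGGT, Theorem 2.1.1]. So all its exponents are equal. By properties 1 and 3 in §2, the largest exponent of $\iota\mathrm{WD}(X|_{G_{F_v}})$ therefore also exceeds the mean of its exponents by less than $\frac12$.

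It remains to compute this mean, which is $\mathrm{wt}(\det X)/2d$. By (1.1) and Proposition 3.4(1),
$$\mathrm{wt}(\det X)=\mathrm{HT}_{\tilde c\tau}(\det{}^{\tilde c}X)+\mathrm{HT}_{\tilde c\tau}(\det X)=dw .$$
Thus $e(\iota\mathrm{WD}(X|_{G_{F_v}}))<w/2+\frac12$. Comparison with Proposition 3.4(2) finishes the proof. ∎

## 5 Applications

### 5.1 Generic weights

**Theorem 5.1.** *Let $n\ge2$ and let $\pi$ have $k$-generic weight. Suppose that $k\ge\lfloor n/2\rfloor$, or that $\pi$ satisfies $(*)$. Then $\theta(\pi_v)<1/(2k)$ for every finite place $v$.*

*Proof.* By Theorem 4.3 with $m=1$, it suffices to show that $k\ge\lfloor n/2\rfloor$ implies (a).

Two disjoint $d$-element subsets of $H_\tau$ have $d\le k$. Adding $k-d$ copies of one fixed element to each gives two members of $S^kH_\tau$ with different indices. So the two sums differ by at least $\binom{n+k-1}{k}\ge n\ge d$. ∎

**Corollary 5.2.** *Corollary 1.3 holds, with an implied constant depending only on $n$, $\delta$ and $[F:\mathbb Q]$.*

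*Proof.* Put $k=\lfloor T^\delta\rfloor$ and $N=\binom{n+k-1}{k}\le(k+1)^{n-1}$. We may assume that $T$ is an integer and that $k\ge\lfloor n/2\rfloor$. Since $2k\ge T^\delta$, Theorem 5.1 reduces us to counting the weights which are not $k$-generic. As $H_{\tau c}=w-H_\tau$, only the $\tau$ in a CM type matter.

Fix such a $\tau$, with gaps $g_1,\dots,g_{n-1}$. By partial summation, the difference of two members of $S^kH_\tau$ with different indices is $\sum t_ig_i$, for a nonzero $t\in\mathbb Z^{n-1}$ with $\max|t_i|\le k$.

There are $O(s^{n-2})$ vectors $t$ with $\max|t_i|=s$. Given one of them, fix all the gaps except one whose coefficient is $\pm s$. At most $2N/s+1$ values of the remaining gap satisfy $|\sum t_ig_i|<N$. Since $n\ge3$, the exceptional proportion is
$$\ll\frac1T\sum_{s=1}^ks^{n-2}\Big(\frac Ns+1\Big)\ll\frac{k^{2n-3}}T .$$
Summing over the CM type gives the result. ∎

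Further amplification is available when the weights at different embeddings are independent. This is of interest already for $k=1$ and $F$ totally real.

**Corollary 5.3.** *Let $\pi$ satisfy $(*)$, let $v\mid p$, and put $f=[F_v:\mathbb Q_p]$. Suppose that $S^kH_{\tau_1}+\dots+S^kH_{\tau_f}$ is well spaced whenever $\tau_1,\dots,\tau_f$ are distinct embeddings of $F$. Then $\theta(\pi_v)<1/(2kf)$.*

*Proof.* Let $\widetilde F$ be the Galois closure of $F$, which is CM, and fix a place $\tilde v\mid p$ of it. Exactly $f$ embeddings $\sigma:F\hookrightarrow\widetilde F$ pull $\tilde v$ back to $v$. Transport $\pi$ to the subfield $\sigma(F)$ along each of them, and apply Theorem 4.3 to the resulting $f$ representations. ∎

### 5.2 Weights with large gaps

Let $g(\pi)$ be the smallest gap of $\pi$, and put $\Delta(\pi):=\max_\tau(\max H_\tau-\min H_\tau)$.

**Theorem 5.4.** *Let $n\ge2$. For $1\le j\le m$, let $\pi_j$ be a cohomological cuspidal automorphic representation of $\mathrm{GL}_n$ over a CM field $F_j$, satisfying $(*)$. Let $v_j$ be places of the $F_j$ above one prime $p$. If*
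$$g(\pi_j)\ge n^m+\sum_{i<j}\Delta(\pi_i)\qquad(1\le j\le m),\tag{5.1}$$
*then $\sum_j\theta(\pi_{j,v_j})<\frac12$. Consequently Theorem 1.4 holds.*

*Proof.* Let $F$ be a CM field, Galois over $\mathbb Q$, into which all the $F_j$ embed. Fix a place $v\mid p$ of $F$. The group $\mathrm{Gal}(F/\mathbb Q)$ acts transitively on the places above $p$, so we may embed each $F_j$ in such a way that $v$ induces $v_j$.

Consider two members of $H_{1,\tau}+\dots+H_{m,\tau}$ with different indices, and let $j$ be the last position at which the indices differ. The two members differ by at least
$$g(\pi_j)-\sum_{i<j}\Delta(\pi_i)\ge n^m .$$
So this family is well spaced, and Theorem 4.3 with all $k_j=1$ gives the inequality.

Suppose that Theorem 1.4 fails for some $n$, $p$ and $\eta$. Then there are representations $\pi$ satisfying $(*)$, with $g(\pi)$ arbitrarily large, such that $\theta(\pi_v)\ge\eta$ at some place above $p$. Take $m\ge1/(2\eta)$, and choose $m$ of them successively so that (5.1) holds. Their exponents sum to at least $\frac12$, which is a contradiction. ∎
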